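\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\pgl}{\mathrm{PGL}_n(\mathbb{C})}
\newcommand{\cp}{\mathbb{C}\mathrm{P}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\title[Monodromy of equations of higher order]{Monodromy representations of\\ linear differential equations of higher order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an analogue of the Gallo-Kapovich-Marden theorem for equations of any order $n$. Every non-resonant representation of a genus $g$ surface group into $\pgl$ is the monodromy of an equation on some Riemann surface with at most $(n^2-4)(g-1)+n-1$ apparent singularities. This applies to an open set of representations of full measure and, for $g\geq 3$, to all Zariski dense Hitchin representations. A matching lower bound determines the least number of apparent singularities for almost every representation. We also treat surfaces with regular singular punctures.
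\end{abstract}

\maketitle

\section{Introduction}

Let $S_{g,k}$ be an oriented surface of genus $g$ with $k\geq 0$ punctures and negative Euler characteristic, let $\pi$ be its fundamental group, and let $n\geq 2$. Consider a complex structure on $S_{g,k}$, and a linear differential equation of order $n$ with regular singularities at the punctures. The ratios of its solutions define a holomorphic map $f$ from the universal cover to $\cp^{n-1}$. This map has
\begin{itemize}
\item a \textit{monodromy representation} $\rho:\pi\to\pgl$, and
\item a number $N(f)$ of \textit{apparent singularities}, which are the zeros of the Wronskian, counted with multiplicity.
\end{itemize}
Precise definitions are in \S2. When $n=2$, the map $f$ is the developing map of a projective structure with $N(f)$ branch points.

It is a problem going back to Poincar\'e \cite{Poi} to find how many apparent singularities are needed to realize a given $\rho$. For a \textit{fixed} complex structure, a count of parameters gives
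\[
h=(n^2-1)(g-1)+\tfrac12kn(n-1).
\]
Ohtsuki \cite{Oht} proved the corresponding upper bound, which is $h+g$ in his setting since he prescribes a monodromy in $\mathrm{GL}_n(\C)$. If the complex structure is allowed to vary, one can hope that each of its moduli removes one apparent singularity, leaving
\begin{equation}\label{N0}
N_0=h-(3g-3+k)=(n^2-4)(g-1)+\tfrac12k(n+1)(n-2).
\end{equation}

For $n=2$ we have $N_0=0$, and this hope is confirmed by the theorem of Gallo-Kapovich-Marden \cite{GKM}: a non-elementary representation of a closed surface group is realized with at most one branch point. Gupta and Mj \cite{GM} proved the analogue for irregular singularities, answering a question from \cite{AB}. Regular singularities and prescribed branching were treated later in \cite{FaG,GG,LF}. All these results concern order two. For $n\geq3$, the equations without apparent singularities are the opers, and their monodromies fill a set of positive codimension (see \cite{San}).

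We show that the count \eqref{N0} is attained in every order. Say that an element of $\pgl$, with eigenvalues $\lambda_1,\dots,\lambda_n$ up to scale, is \textit{$K$-non-resonant} if
\[
|\lambda_1|^{r_1}\cdots|\lambda_n|^{r_n}\neq1\quad\text{for all } r\in\Z^n \text{ with } \textstyle\sum r_j=0 \text{ and } 0<\max|r_j|\leq K.
\]
A representation $\rho$ is \textit{$K$-non-resonant} if its monodromy at each puncture has distinct eigenvalues, and there is a pants decomposition, with no pair of pants glued to itself, such that
\begin{itemize}
\item $\rho$ is irreducible on each pair of pants, and
\item the image of each of the $3g-3+k$ curves is $K$-non-resonant.
\end{itemize}

\begin{thm}\label{thm1}
There is a constant $K=K(n,g,k)$ such that every $K$-non-resonant representation $\rho:\pi\to\pgl$ is the monodromy of an equation $f$, for some complex structure on $S_{g,k}$, with
\[
N(f)\leq N_0\quad\text{if }k>0,\qquad\qquad N(f)\leq N_0+n-1\quad\text{if }k=0.
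\]
\end{thm}

When $k=0$, the residue of $N(f)$ modulo $n$ is determined by the obstruction to lifting $\rho$ to $\mathrm{SL}_n(\C)$. This accounts for the term $n-1$, as it does for the branch point in \cite{GKM}. With this understood, the bounds are sharp.

\begin{thm}\label{thm2}
Let $(g,k)\neq(1,1)$. The representations in Theorem \ref{thm1} form an open set of full measure in $\mathrm{Hom}(\pi,\pgl)$. For almost every $\rho$, every equation with monodromy $\rho$ has at least $N_0$ distinct apparent singularities.

Hence for almost every $\rho$ the least value of $N(f)$ is $N_0$ if $k>0$, and is the least integer $\geq (n^2-4)(g-1)$ in the residue class determined by $\rho$ if $k=0$.
\end{thm}

The hypothesis can also be verified for representations of geometric interest.

\begin{thm}\label{thm3}
Let $k=0$ and $g\geq3$. A Hitchin representation into $\mathrm{PSL}_n(\R)$ that is not conjugate to its dual is $K$-non-resonant for every $K$. In particular, the conclusion of Theorem \ref{thm1} holds for every Zariski dense Hitchin representation.
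\end{thm}

For $n=2$, a non-resonant element is a loxodromic one. Part A of \cite{GKM} finds a decomposition into Schottky pants for any non-elementary representation, and starting from it our construction recovers their existence theorem (see \S3.5). For $n\geq 3$ we do not characterize all the representations that satisfy the bound. Some hypothesis is needed (see \S2.1), and there are representations with infinite image in which every simple loop has finite order \cite{KS}. We do not compute $K$, and we do not treat irregular singularities.\\

As in \cite{GKM}, the proof of Theorem \ref{thm1} assembles $f$ from pairs of pants. A curve in $\cp^{n-1}$ cannot be built by cutting and pasting, so we glue sections of vector bundles across long necks instead. This works when two conditions hold. The local exponents, which may be shifted by integers, must lie close to a certain plane determined by $\rho$; and certain bundles on the thrice-punctured sphere must have no cohomology. The second condition is transcendental in $\rho$, and the main difficulty is to meet both for a given representation. We first show, by a saddle point degeneration, that the second condition cannot fail on a whole coset of a finite-index lattice of shifts. A Noetherian induction then produces a good shift near the required plane.

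Several of the tools have precedents. The matching of Laurent series along a pants decomposition appears in the work of Gavrylenko-Lisovyy \cite{GL} on tau functions. The local model at the saddle point is the parabolic cylinder model of Its and of Deift-Zhou \cite{DZ}. The induction is in the spirit of the work of Bell-Ghioca-Tucker \cite{BGT} on return times in Noetherian spaces. For another recent realization theorem with varying complex structure, in rank two and by different methods, see Lin-Markovi\'c \cite{LM}.

\section{Preliminaries}

This section fixes terminology and collects the facts used later. We write $\Z^n_0\subset\R^n_0$ for the vectors with coordinate sum zero, $\mathbf 1=(1,\dots,1)$, and $\omega$ for the canonical bundle of a Riemann surface.

\subsection{Equations and apparent singularities}

Let $X$ be a closed Riemann surface and $D\subset X$ a set of $k$ points, with $X\setminus D$ marked by $S_{g,k}$. An \textit{equation} with monodromy $\rho$ is a $\rho$-equivariant holomorphic map
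\[
f:\widetilde{X\setminus D}\to\cp^{n-1}
\]
whose image lies in no hyperplane, and which near each point of $D$ is given by a basis of solutions of a differential equation with a regular singularity.

Locally, write $f=[y_1:\dots:y_n]$, where the $y_i$ have no common zero. They solve a unique monic differential equation of order $n$, which is singular exactly at the zeros of their Wronskian. The divisor of these zeros on $X\setminus D$ depends only on $f$, and $N(f)$ is its degree.

If $k=0$, the Wronskian is a section of $\det f^*T\cp^{n-1}\otimes\omega^{n(n-1)/2}$, so
\[
N(f)=\deg f^*T\cp^{n-1}+n(n-1)(g-1).
\]
Write the flat projective bundle of $\rho$ as $\mathbb P(E)$, so that $f$ is a line subbundle $L\subset E$. The first term is then $\deg E-n\deg L$. Thus $N(f)$ is congruent modulo $n$ to $\deg E$, which represents the obstruction to lifting $\rho$.

\medskip
\textit{Example.} If $\rho$ is unitary, the first term is positive, as one sees by pulling back the Fubini-Study form. So the bound in Theorem \ref{thm1} fails for unitary representations when $n=2$, and when $n=3$ and $g\geq3$.

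\subsection{Exponents}

Let $V$ be a local system of rank $n$ on a punctured sphere, with diagonalizable local monodromies. We view a holomorphic section of the associated flat bundle as an equivariant map $y$ from the universal cover to $\C^n$. The values of $y$ on any open set span an invariant subspace, by analytic continuation. Hence:
\begin{equation}\label{span}
\text{if $V$ is irreducible and $y\neq0$, no germ of $y$ lies in a proper subspace.}
\end{equation}

At a puncture $c$ with local coordinate $z$, let $e_1,\dots,e_n$ be an eigenbasis of the monodromy. \textit{Exponents} at $c$ are numbers $a_{c,j}$ such that the eigenvalues are $e^{2\pi i a_{c,j}}$; equivalently, the sections $z^{a_{c,j}}e_j$ are single-valued. A choice $a=(a_{c,j})$ of exponents extends the flat bundle to a bundle $E(V,a)$ on $\cp^1$, whose sections near $c$ are
\begin{equation}\label{local}
y=\sum_j z^{a_{c,j}}\varphi_{c,j}(z)\,e_j,\qquad \varphi_{c,j}\text{ holomorphic}.
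\end{equation}
The connection is logarithmic, and its residues have eigenvalues $a_{c,j}$. Therefore
\[
\deg E(V,a)=-\sum a_{c,j},\qquad \chi(E(V,a))=n-\sum a_{c,j}.
\]

\subsection{Local systems on a pair of pants}

Let $\MM$ be the set of isomorphism classes of pairs $(V,a)$ as follows: $V$ is an irreducible local system of rank $n$ on $\cp^1\setminus\{0,1,\infty\}$, each local monodromy has distinct eigenvalues, and $a\in\C^{3n}$ is a choice of exponents with sum $n$. Thus $\chi(E(V,a))=0$. The lattice $\LL=\Z^{3n}_0$ acts on $\MM$ by the Schlesinger transformations $(V,a)+m=(V,a+m)$. Let
\[
\Theta=\{(V,a)\in\MM\ \vert\ H^0(E(V,a))\neq0\}.
\]
Outside $\Theta$, both $H^0$ and $H^1$ vanish. Adding $\mathbf 1$ at one puncture and subtracting it at another does not change the isomorphism class of the bundle, so it preserves $\Theta$.

A \textit{family} over an algebraic variety $B$, possibly reducible, is an algebraic vector bundle on $\cp^1\times B$ with a relative connection having logarithmic poles at $0,1,\infty$, together with regular functions $a_{c,j}$ of sum $n$ listing the eigenvalues of the residues. Let $B^\circ\subset B$ be the set of points that define elements of $\MM$, with the topology induced by the Zariski topology. We declare a subset of $\MM$ to be \textit{closed} if its preimage in $B^\circ$ is closed for every family.

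Call $a$ \textit{generic} if no difference $a_{c,i}-a_{c,j}$ with $i\neq j$ is an integer, and no non-empty proper subset of its $3n$ entries has integer sum.

\begin{lem}\label{noeth}
The space $\MM$ is Noetherian, $\Theta$ is closed, and $\LL$ acts by homeomorphisms. A non-empty closed set that is invariant under a finite-index subgroup of $\LL$ contains a point with generic exponents.
\end{lem}

\begin{proof}
We use a standard bound on splitting types (see \cite{AnB}). Write $E(V,a)=\bigoplus\mathcal O(d_i)$ with $d_1\geq\dots\geq d_n$. Logarithmic $1$-forms are sections of $\mathcal O(1)$. If $d_i-d_{i+1}\geq2$, the sum of the first $i$ summands would therefore have zero second fundamental form, contradicting irreducibility. So finitely many bundles occur. The logarithmic connections on each form an affine space. After ordering the eigenvalues, we obtain one family for which $B^\circ\to\MM$ is onto. Hence $\MM$ is Noetherian.

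The set $\Theta$ is closed by semicontinuity. Changing one exponent by $\pm1$ is an elementary modification of the bundle. It can be carried out in any family over the Zariski open set where the eigenvalues of that residue are distinct. Composing such modifications shows that each element of $\LL$ acts continuously.

Let $Y$ be as in the last assertion, and let $Z\subset B$ be the Zariski closure of its preimage in the surjective family. The image of $Z$ under $a$ is constructible and contains a coset of a finite-index subgroup of $\LL$. It thus contains a non-empty Zariski open subset of the hyperplane $\sum a_{c,j}=n$, so some point of $Z$ has generic exponents. Its monodromy is irreducible, since the exponents of a sub-local system have integer sum. This point lies in $Z\cap B^\circ$, which is the preimage of $Y$.
\end{proof}

\subsection{Hitchin representations}

Let $k=0$. A representation into $\mathrm{PSL}_n(\R)$ is \textit{Hitchin} if it can be deformed to the composition of a Fuchsian representation with the irreducible representation of $\mathrm{PSL}_2(\R)$. It lifts to $\mathrm{SL}_n(\R)$. The following results are used only in \S5. Part (a) is from \cite{Lab}, and parts (b) and (c) are Theorems 1.6 and 1.1 of \cite{BCL}.

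\begin{thm}[Labourie, Bridgeman-Canary-Labourie]\label{hit}
Let $\rho$ be Hitchin.
\begin{itemize}
\item[(a)] For $\gamma\neq1$, the eigenvalues of $\rho(\gamma)$ are real and have distinct moduli. There is an equivariant map from $\partial_\infty\pi$ to the flag variety that sends distinct points to transverse flags, and the attracting point of $\gamma$ to the attracting flag of $\rho(\gamma)$.
\item[(b)] If $\gamma$ and $\delta$ have disjoint axes, then any $n$ of the $2n$ eigenlines of $\rho(\gamma)$ and $\rho(\delta)$ are independent.
\item[(c)] If $g\geq3$, then $\rho$ is determined among Hitchin representations, up to conjugacy, by the spectral radii of the non-separating simple closed curves.
\end{itemize}
\end{thm}

\section{Proof of Theorem \ref{thm1}}

The first two subsections show that $\Theta$ can be avoided by suitable shifts. In \S3.3 we use this to choose exponents for $\rho$, and in \S3.4 we construct the equation.

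\subsection{Large shifts $\longrightarrow$ vanishing of cohomology}

\begin{prop}\label{saddle}
Let $(V,a)\in\MM$ have generic exponents. There is an $m\in\LL$ such that $(V,a+sm)\notin\Theta$ for all large integers $s$.
\end{prop}

\begin{proof}
We construct a bundle $F$ that has one more singular point, show that it has no sections, and then show that it is the limit of $E(V,a+sm)$.

\medskip
\textit{Step 1: The bundle $F$.} For $c\in\{0,1,\infty\}$, let $L_c$ be the $n$-th eigenline at $c$ and $H_c$ the sum of the others. Compare these subspaces by transport in the upper half-plane. After renumbering the eigenlines at $0$ and at $1$, we may assume that $L_\infty$ lies in neither $H_0$ nor $H_1$. Put
\[
\mu=a_{0,n}+a_{1,n}+a_{\infty,n}-1\notin\Z .
\]

For $0<t<1$, the only critical point of $t\log|z|+(1-t)\log|1-z|$ is $z=t$. The level set through it is a figure eight, symmetric about the real axis. Its complement consists of three discs $\Omega_c\ni c$, and $V=H_c\oplus L_c$ on $\Omega_c\setminus\{c\}$. For $c=0,1$, we have $V=H_c\oplus L_\infty$ along the arc $\partial\Omega_c\setminus\{t\}$. Across this arc, glue $H_c$ to $H_\infty$ by projection along $L_\infty$, and glue $L_c$ to $L_\infty$ by projection along $H_c$. This defines local systems $V'$ and $V''$, of ranks $n-1$ and $1$, on $\cp^1\setminus\{0,1,\infty,t\}$.

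The exponents of a local system have integer sum, so $-\mu$ is an exponent of $V''$ at $t$, and $\mu$ is an exponent of $\det V'$. Four quadrants meet at $t$. The left and right ones carry the hyperplanes $H_0$ and $H_1$ of the fibre $V_t$. The upper and lower ones lie in $\Omega_\infty$, and carry two determinations $L^\pm$ of $L_\infty$. If $\eta_c$ is an equation of $H_c$ and $l^\pm$ spans $L^\pm$, the monodromy of $V''$ at $t$ is, up to inversion, the cross-ratio
\begin{equation}\label{cr}
\frac{\eta_0(l^+)\,\eta_1(l^-)}{\eta_0(l^-)\,\eta_1(l^+)} .
\end{equation}
This is not $1$, since $\mu\notin\Z$. Hence
\[
V_t=(H_0\cap H_1)\oplus U,\qquad U=L^+\oplus L^- .
\]
Near $t$, the system $V'$ is thus the sum of the trivial system $H_0\cap H_1$ and a system of rank one and exponent $\mu$, built from the lines $H_c\cap U$.

Extend $V'$ to a bundle $F'_t$ using the exponents $a_{c,j}$ for $j<n$, and $(0,\dots,0,\mu)$ at $t$. Extend $V''$ to $F''_t$ using the exponents $a_{c,n}$, and $-\mu$ at $t$. Both have $\chi=0$; in particular $F''_t\cong\mathcal O(-1)$. Let $F=F'_t\oplus F''_t$.

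\medskip
\textit{Step 2: $H^0(F)=0$ for some rational $t$.} The system $V'$ is irreducible, since a proper subsystem would give a non-empty proper subset of the entries of $a$ with integer sum. Its monodromy is locally constant in $t$, so we may continue it isomonodromically to nearby complex $t$.

For $p\in\Z$, define $F'_t(p)$ by replacing $\mu$ with $\mu+p$. These bundles decrease with $p$, have $\chi=-p$, and vary holomorphically with $t$. Near $t$, a section has the form
\[
y_0(z)+(z-t)^{\mu+p}\varphi(z)\,b,
\]
where $y_0$ takes values in $H_0\cap H_1$ and $b$ is flat. By \eqref{span}, $\varphi\not\equiv0$ for a non-zero global section. Hence $H^0(F'_t(p))=0$ for $p\gg0$. The same argument for $\omega\otimes F'_t(p)^*$ gives $H^1(F'_t(p))=0$ for $p\ll0$.

Choose a real $t$ at which $h^0(F'_t(p))$ is locally constant for every $p$; this excludes a countable set. Every section then extends to a holomorphic family of sections. Call $p$ a \textit{jump} if $F'_t(p)$ has a section with $\varphi(t)\neq0$. Extend such a section, and differentiate it in $t$ at fixed $z$ in a flat frame. This preserves the form \eqref{local} at $0,1,\infty$. The derivative is thus a section of $F'_t(p-1)$, with leading coefficient $-(\mu+p)\varphi(t)\neq0$. So if $p$ is a jump, then so is $p-1$.

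Suppose $h^0(F'_t)>0$. Then some $p\geq0$ is a jump, and hence every $p<0$ is. This gives $h^0(F'_t(p))=h^0(F'_t)-p$, and so $h^1(F'_t(p))=h^0(F'_t)>0$, for all $p<0$. That is a contradiction. Thus $h^0(F'_t)=0$, and this persists for a nearby rational $t$, which we now fix.

\medskip
\textit{Step 3: Comparison away from $t$.} Write $t=p_0/(p_0+p_1)$ with positive integers $p_0,p_1$. Let $m$ shift the $n$-th exponents at $0,1,\infty$ by $p_0$, $p_1$ and $-p_0-p_1$. Put $E_s=E(V,a+sm)$ and
\[
w=\Big(\frac zt\Big)^{p_0}\Big(\frac{1-z}{1-t}\Big)^{p_1},\qquad G_s=s^{-\mu}w^s .
\]
Locally uniformly, $G_s\to0$ on $\Omega_0\cup\Omega_1$ and $G_s^{-1}\to0$ on $\Omega_\infty$.

We construct isomorphisms $F\to E_s$ over the sets of a fixed finite open cover, whose transition maps tend to the identity locally uniformly. Over $\Omega_c$, use $1\oplus G_s$ on $H_c\oplus L_c$. Over thin disjoint neighbourhoods of the two arcs $\partial\Omega_c\setminus\{t\}$, use $1\oplus G_s$ on $H_c\oplus L_\infty$. By the gluing rule of Step 1, the transition maps are unipotent. Their off-diagonal block is a constant matrix times $G_s$ in $\Omega_0\cup\Omega_1$, and times $G_s^{-1}$ in $\Omega_\infty$. So they tend to the identity.

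\medskip
\textit{Step 4: Comparison near $t$.} Choose a coordinate $\xi$ on a disc $\Delta$ about $t$, real and increasing on the real axis, such that $w=e^{-\xi^2/2}$. The punctured disc is covered by four open half-discs, each made of two adjacent quadrants and the ray between them. On each we have the map $1\oplus G_s$ on $H_c\oplus L^\pm$. It suffices to find an isomorphism over $\Delta$ that is asymptotic to these four maps.

Consider the equation
\[
Y''+\zeta Y'-\mu Y=0,
\]
which is solved by the parabolic cylinder functions $e^{-\zeta^2/4}D_\mu(\pm i\zeta)$ and $e^{-\zeta^2/4}D_{-\mu-1}(\pm\zeta)$. Recall that $D_\nu(x)\sim x^\nu e^{-x^2/4}$ for $|\arg x|<3\pi/4$ (see \cite[\S16.5]{WW}). On each of the four corresponding half-planes, given a branch of $\log\zeta$, there is therefore a basis of solutions
\[
u\sim\zeta^\mu,\qquad v\sim\zeta^{-\mu-1}e^{-\zeta^2/2}.
\]
These asymptotics are uniform in closed subsectors and may be differentiated.

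Let $(b,l)$ be the basis dual to $(u,v)$. Then $\Psi(\zeta)=u(\zeta)b+v(\zeta)l$ is evaluation at $\zeta$. So it is independent of the half-plane, and $\Psi,\Psi'$ are linearly independent at every $\zeta$.

Pass to an adjacent half-plane, continuing the branch of $\log\zeta$. If the common quadrant is the upper or lower one, then $u$ is recessive and unchanged, and $v$ changes by a multiple of $u$. So $l$ is unchanged and $b$ changes by a multiple of $l$. If the common quadrant is the left or right one, then likewise $b$ is unchanged and $l$ changes by a multiple of $b$. These are the gluing rules of Step 1, for four lines in the dual of the solution space.

After a full turn $l$ is multiplied by $e^{2\pi i\mu}$, as is a flat section of $V''$. So these four lines have the cross-ratio \eqref{cr}. We may thus identify the dual of the solution space with $U$, so that they become $H_0\cap U$, $H_1\cap U$ and $L^\pm$. The sections $\xi^\mu b$ and $\xi^{-\mu}l$, with a basis of $H_0\cap H_1$, then form a frame of $F$ over $\Delta$.

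Put $\zeta=\sqrt s\,\xi$. Define $F\to E_s$ over $\Delta$ to be the identity on $H_0\cap H_1$, and
\[
\xi^\mu b\mapsto s^{-\mu/2}\Psi(\zeta),\qquad \xi^{-\mu}l\mapsto-s^{-\mu/2}\Psi'(\zeta).
\]
On each half-disc, its composition with $(1\oplus G_s)^{-1}$ acts on these two frame vectors by
\[
\begin{pmatrix}\zeta^{-\mu}u&-\zeta^{-\mu}u'\\ \zeta^{\mu}e^{\zeta^2/2}v&-\zeta^{\mu}e^{\zeta^2/2}v'\end{pmatrix}=I+O(1/\zeta).
\]
This tends to the identity locally uniformly, as required.

Finally, suppose that $E_s$ has a non-zero section for infinitely many $s$. Represent it by sections of $F$ over the sets of the cover. Shrink the cover twice, and normalize the maximum norm over the smallest cover to be $1$. The transition maps give uniform bounds over the intermediate cover. By Montel's theorem, a subsequence converges to a non-zero global section of $F$. This contradicts Step 2.
\end{proof}

\begin{cor}\label{aper}
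The set $\Theta$ contains no orbit of a finite-index subgroup of $\LL$.
\end{cor}

\begin{proof}
If $\Lambda$ has finite index, then $\bigcap_{m\in\Lambda}(\Theta-m)$ is closed and $\Lambda$-invariant. By Proposition \ref{saddle} it has no point with generic exponents. By Lemma \ref{noeth} it is empty.
\end{proof}

\subsection{Shifts near a subspace}

\begin{lem}\label{recur}
Let $\Lambda$ be a lattice in a Euclidean space $\Lambda_\R$, acting by homeomorphisms on a Noetherian space $\mathcal N$. Let $Y\subset\mathcal N$ be a closed set that contains no orbit, and let $0<\epsilon<1$. There is a finite set $\mathcal F$ of non-zero homomorphisms $\Lambda\to\Z$ with the following property.

If $\Pi\subset\Lambda_\R$ is a linear subspace on which no element of $\mathcal F$ vanishes identically, then for all $x\in\mathcal N$ and $p\in\Lambda_\R$ there is an $m\in\Lambda$ with
\[
\mathrm{dist}(m,\,p+\Pi)<\epsilon\qquad\text{and}\qquad x+m\notin Y.
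\]
\end{lem}

\begin{proof}
We first recall a form of Kronecker's theorem. If $\Lambda'\subset\Lambda$ has finite index, then finitely many conditions of the stated kind ensure that $\Pi+\Lambda'$ is $\epsilon$-dense. To see this, take a trigonometric polynomial on $\Lambda_\R/\Lambda'$ that has positive mean and is negative outside the $\epsilon$-ball about $0$. If none of its non-zero frequencies vanishes on $\Pi$, then its average over any translate of $\Pi$ is positive, so that translate meets the ball.

This proves the lemma for $Y=\emptyset$. Now let $Y\neq\emptyset$. By Noetherian induction, assume the lemma for all proper closed subsets of $Y$ and all $\epsilon$. The stabilizer $\Lambda'$ of $Y$ is a proper subgroup, since $Y$ contains no orbit. For $v\notin\Lambda'$, the closed set
\[
Y_v=Y\cap(Y-v)
\]
depends only on the class of $v$ in $\Lambda/\Lambda'$. It is a proper subset of $Y$. Indeed, if $Y+v\subset Y$, then the descending chain $Y+jv$ stabilizes, which forces $Y+v=Y$.

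We claim that there is a finite set $\Sigma$ of non-zero classes in $\Lambda/\Lambda'$ such that, under finitely many conditions, $\Pi$ passes within $\epsilon/2$ of some $v\in\Lambda$ whose class is in $\Sigma$. If $\Lambda'$ has finite index, this follows from the first paragraph. Otherwise, let $\mathrm{pr}$ be the orthogonal projection onto $(\Lambda')^\perp$. Fix a non-zero homomorphism that kills $\Lambda'$, and require that it does not vanish on $\Pi$. Then $\Pi$ contains a vector $u$ with $|\mathrm{pr}\,u|=1$. By the pigeonhole principle, there is a $J$ depending only on $\Lambda$ and $\epsilon$ such that some $ju$ with $1\leq j\leq J$ is within $\epsilon/2$ of some $v\in\Lambda$. Then $0<|\mathrm{pr}\,v|<J+1$, which leaves finitely many non-zero classes. This proves the claim.

Let $\mathcal F$ consist of the homomorphisms used in the claim, and those given by the inductive hypothesis for $(Y_v,\epsilon/2)$ as $v$ runs over $\Sigma$. Given $\Pi$, choose $v$ as in the claim. There is an $m$ within $\epsilon/2$ of $p+\Pi$ with $x+m\notin Y_v$. Then either $m$ or $m+v$ has the required properties.
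\end{proof}

\subsection{Representation $\longrightarrow$ exponents}

Fix a $K$-non-resonant representation $\rho$ and its pants decomposition; the constant $K\geq1$ is chosen below. We assume that the decomposition has at least one curve, and return to $(g,k)=(0,3)$ in \S3.5.

Identify each pair of pants $P$ with $\cp^1\setminus\{0,1,\infty\}$, and lift the restriction of $\rho$ to a local system $V_P$. Each curve of the decomposition corresponds to two ends $c,c'$ of pairs of pants, which we call \textit{interior} ends. Their monodromies are inverse up to a scalar, and we use the same eigenbasis at both. Put
\[
\varepsilon_1=\varepsilon_2=0,\qquad\varepsilon_j=1\quad(j\geq3).
\]

\begin{prop}\label{expo}
If $K$ is large enough in terms of $n,g,k$, then there are exponents $a_P$ for the $V_P$ with the following properties, where $E_P=E(V_P,a_P)$.
\begin{itemize}
\item[(i)] For each curve there is a $\sigma\in\C$ with $a_{c,j}+a_{c',j}=\sigma+\varepsilon_j$ for all $j$.
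\item[(ii)] Every $\chi(E_P)$ equals $1$, except that for $k=0$ one of them may lie in $\{1,\dots,n\}$.
\item[(iii)] For each curve, $\Im a_{c,1}\neq\Im a_{c,2}$. If $\alpha,\beta\in\R$ are chosen so that $x_j=\Re a_{c,j}-\alpha\Im a_{c,j}-\beta$ vanishes for $j=1,2$, then $0<x_j<1$ for $j\geq3$.
\item[(iv)] $H^1(E_P)=0$, and $E_P$ has a section $y_P^0$ whose coefficients $\varphi^0_{c,1}(0)$ and $\varphi^0_{c,2}(0)$ in \eqref{local} are non-zero at every interior end $c$ of $P$.
\end{itemize}
\end{prop}

\begin{proof}
The numbers $-2\pi\Im a_{c,j}$ are the logarithms of the moduli of the eigenvalues, so at an interior end they are distinct. Number the eigenlines so that $j=1,2$ give the largest and the smallest.

Start with any exponents satisfying (i). Adding an integer vector at $c$ and subtracting it at $c'$ preserves (i), and moves any desired amount of Euler characteristic between adjacent pants. So we may arrange that $\chi(E_P)=1$ for all but one $P$, which we take to contain a puncture if $k>0$. In that case we correct the last one at the puncture. If $k=0$, we add a multiple of $\mathbf 1$ at one of its ends; this preserves (i) and changes $\chi$ by any multiple of $n$. Thus (i) and (ii) hold.

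Let $\Lambda$ be the sum of one copy of $\Z^n_0$ for each curve and each puncture. It acts on the exponents, by $(m,-m)$ at the two ends of a curve, and preserves (i) and (ii). We look for a shift in $\Lambda$ that gives (iii) and (iv).

Let $\delta_{c,j}$ be the standard basis of $\Z^{3n}$. For an interior end $c$ of $P$ and $j\in\{1,2\}$, consider the point
\[
\big(V_P,\ a_P+\chi(E_P)\,\delta_{c,j}\big)\in\MM .
\]
These points form a point $x$ of a finite product $\mathcal N$ of copies of $\MM$. With the product topology, $\mathcal N$ is Noetherian and $\Lambda$ acts on it by homeomorphisms. Let $Y\subset\mathcal N$ be the closed set where some coordinate lies in $\Theta$.

Property (iv) holds if $x\notin Y$. Indeed, the vanishing of $H^1$ passes from a bundle to a larger one of the same rank. So $H^1$ vanishes for $E(V_P,a_P+\delta_{c,j})$ and for $E_P$. Each $\varphi_{c,j}(0)$ is then a non-zero functional on $H^0(E_P)$, and a general section will do.

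The set $Y$ contains no $\Lambda$-orbit. Otherwise it contains an orbit closure, whose finitely many irreducible components are permuted by $\Lambda$. Such a component is invariant under a finite-index subgroup, and on it one fixed coordinate lies in $\Theta$. No pair of pants is glued to itself, so $\Lambda$ acts on that coordinate through all of $(\Z^n_0)^3$. Together with the shifts by multiples of $\mathbf 1$, which preserve $\Theta$, this group has finite index in $\LL$. We obtain a contradiction with Corollary \ref{aper}.

Property (iii) holds if, for each curve, the vector $\Re a_c$ is at distance less than $\frac14$ from the plane
\[
(0,0,\tfrac12,\dots,\tfrac12)+\R\,\mathbf 1+\R\,\Im a_c .
\]
Indeed, if $d$ is the difference vector, then $x_j$ equals $\frac12+d_j$ minus a convex combination of $d_1$ and $d_2$, by our numbering.

Let $\Pi\subset\Lambda_\R$ be the sum of the following subspaces: for each curve, the projection of $\R\,\Im a_c$ to $\R^n_0$; for each puncture, all of $\R^n_0$. Then (iii) holds for every shift within $\frac14$ of a certain translate of $\Pi$.

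Apply Lemma \ref{recur} with $\epsilon=\frac14$. The data $\Lambda,\mathcal N,Y$ depend only on $n$ and on the combinatorial type of the decomposition, of which there are finitely many. An element of $\mathcal F$ that vanishes on $\Pi$ gives, for some curve, a relation $\sum r_j\log|\lambda_j|=0$ with $r\in\Z^n_0\setminus\{0\}$ taken from a finite list. If $K$ bounds the entries in this list, there is no such relation, and the lemma provides the required shift.
\end{proof}

\subsection{Exponents $\longrightarrow$ equation}

Fix exponents as in Proposition \ref{expo}. Scale the coordinates at the ends of each $P$ so that the discs $|z|\leq3$ are disjoint. When discussing one curve, we write $a_j=a_{c,j}$, and use primes for objects at $c'$.

\subsubsection{The matching conditions}
Assign to each curve a pair $(\tau,\kappa)\in\C^2$ with $\Re\tau<0$, and put
\[
q=e^\tau,\qquad\zeta_j=e^{\kappa-\tau a_j}.
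\]
Remove the discs of radius $|q|/2$ at $c$ and $c'$, and glue the annuli $|q|/2<|z|<2$ and $|q|/2<|z'|<2$ by $zz'=q$. In the universal cover, glue adjacent lifts of the pants equivariantly by
\[
\log z+\log z'=\tau .
\]
This defines a marked complex structure on $S_{g,k}$.

Suppose that we have a non-zero section $y_P$ of $E_P$ over what remains of each sphere, and that on each annulus the coefficients in \eqref{local} satisfy
\begin{equation}\label{match}
\varphi_j(z)=\zeta_j\,(z')^{\varepsilon_j}\varphi'_j(z'),\qquad j=1,\dots,n.
\end{equation}
By (i), this says that
\begin{equation}\label{prop}
y=e^{\kappa}(z')^{-\sigma}y' .
\end{equation}
So the maps $[y_P]$, extended across the zeros of the $y_P$, fit together to form a $\rho$-equivariant holomorphic map $f$. Its image lies in no hyperplane by \eqref{span}, and it has the form \eqref{local} at the punctures. Thus $f$ is an equation with monodromy $\rho$. It remains to solve \eqref{match}.

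\subsubsection{The linear problem}
Write $\varphi=\varphi^-+\varphi^+$, where $\varphi^-$ is the part of the Laurent series with negative powers. Let $\mathcal B^-$ be the Banach space of tuples, indexed by the interior ends and by $j$, of bounded holomorphic functions on $|z|>1$ that vanish at infinity. Let $\mathcal B^+$ be the space of such tuples of bounded holomorphic functions on $|z|<2$.

Since $H^1(E_P)=0$, any $\varphi^-\in\mathcal B^-$ is the negative part of sections of the $E_P$ defined outside the closed unit discs at the interior ends. These are unique up to the finite-dimensional spaces $H^0(E_P)$, and can be chosen to depend linearly and continuously on $\varphi^-$. Adding $y^0_P$, we obtain sections $y_P$ with negative parts $\varphi^-$ and with
\[
\varphi^+=\varphi^0+B\varphi^- .
\]
Here $B:\mathcal B^-\to\mathcal B^+$ is a bounded operator that does not depend on $\tau$ or $\kappa$.

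Now compare Laurent coefficients in \eqref{match}. For $j\geq3$, it is equivalent to
\begin{equation}\label{m1}
\varphi_j^-(z)=\zeta_j\,\frac qz\,\varphi_j'^{+}(q/z),\qquad
\varphi_j'^{-}(z')=\frac{1}{\zeta_jz'}\,\varphi_j^+(q/z').
\end{equation}
For $j=1,2$, it is equivalent to
\begin{equation}\label{m2}
\begin{split}
\varphi_j^-(z)&=\zeta_j\big(\varphi_j'^{+}(q/z)-\varphi_j'^{+}(0)\big),\\
\varphi_j'^{-}(z')&=\zeta_j^{-1}\big(\varphi_j^+(q/z')-\varphi_j^+(0)\big),
\end{split}
\end{equation}
together with
\begin{equation}\label{m3}
\varphi_j^+(0)=\zeta_j\,\varphi_j'^{+}(0).
\end{equation}
Equations \eqref{m1} and \eqref{m2} also continue the sections to $|z|>|q|/2$, as needed. They have the form $\varphi^-=A\varphi^+$, where $\|A\|$ is at most a constant times the largest, over all curves, of the numbers
\begin{equation}\label{small}
|q\zeta_j^{\pm1}|\quad(j=1,2),\qquad\qquad |q\zeta_j|,\ \ |\zeta_j^{-1}|\quad(j\geq3).
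\end{equation}
When these are small, $\varphi^-=(1-AB)^{-1}A\varphi^0$ solves \eqref{m1} and \eqref{m2}. This solution is continuous in the parameters, and $\varphi^+=\varphi^0+O(\|A\|)$.

\subsubsection{The complex structure}
For each curve there remain the two equations \eqref{m3} and the two parameters $\tau,\kappa$. Since $a_1\neq a_2$, we may specify the parameters by
\begin{align*}
\kappa-\tau a_1&=\log\big(\varphi_1^0(0)/\varphi_1'^{0}(0)\big)+\eta_1\pm2\pi i s,\\
\kappa-\tau a_2&=\log\big(\varphi_2^0(0)/\varphi_2'^{0}(0)\big)+\eta_2,
\end{align*}
where $s$ is a positive integer and $|\eta_1|,|\eta_2|\leq1$. The logarithms exist by (iv).

We have $\tau=\pm2\pi is/(a_2-a_1)+O(1)$. As $a_2-a_1$ is not real, one choice of sign gives $\Re\tau=-sT+O(1)$ with $T>0$. In
\[
\log|\zeta_j|=\Re\kappa-\Re\tau\,\Re a_j+\Im\tau\,\Im a_j ,
\]
the coefficient of $s$ is $T\Re a_j$ plus an affine function of $\Im a_j$, and it vanishes for $j=1,2$. It therefore equals $Tx_j$. Thus
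\[
\log|q|=-sT+O(1),\qquad\log|\zeta_j|=sTx_j+O(1).
\]
By (iii), all the numbers \eqref{small} tend to zero as $s\to\infty$, uniformly in the $\eta_j$.

Let $\eta$ be the vector of all the $\eta_j$, for all curves. The equations \eqref{m3} now take the form $\eta=R_s(\eta)$, where $R_s$ is continuous on the closed unit polydisc and tends uniformly to zero. For large $s$ there is a solution, by Brouwer's theorem. This solves \eqref{match}, and gives the equation $f$.

\subsection{Concluding the proof}

Dividing out a zero of $y_P$ only lowers the order of its Wronskian. So $N(f)$ is at most the number of zeros of the Wronskians of the $y_P$, with each neck counted once.

The Wronskian of $y_P$ is a section of $\det E_P\otimes\omega(0+1+\infty)^{n(n-1)/2}$. This line bundle has degree
\[
d_P=\chi(E_P)-1+\tfrac12(n-1)(n-2).
\]
In its natural frame over the disc at an end $c$, the Wronskian is the function
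\[
W_c=z^{-\sum_ja_{c,j}}\det(y,\theta y,\dots,\theta^{n-1}y),\qquad\theta=z\,\frac d{dz}.
\]
At each interior end, choose a circle of radius close to $1$ on which $W_c$ has no zero, and let $\nu_c$ be the winding number of $W_c$ along it. The part of $P$ outside these circles contains $d_P-\sum_c\nu_c$ zeros, including any at the punctures.

By \eqref{prop} and (i), $W_c$ is a constant multiple of $(z')^{n-2}W_{c'}$ on a neck. The annulus between the two circles therefore contains $\nu_c+\nu_{c'}+n-2$ zeros. Adding up,
\begin{align*}
N(f)&\leq\tfrac12(n-1)(n-2)(2g-2+k)+(n-2)(3g-3+k)+\sum_P\big(\chi(E_P)-1\big)\\
&=N_0+\sum_P\big(\chi(E_P)-1\big).
\end{align*}
By (ii), this is the required bound.

If $(g,k)=(0,3)$, choose any exponents with $\chi(E_P)=1$ and any non-zero section. Its Wronskian has $d_P=N_0$ zeros. This proves Theorem \ref{thm1}. \qed

\medskip
\textit{Remark.} For $n=2$ the set $\Theta$ is empty, since a section would have a non-zero Wronskian in a line bundle of degree $-1$. Proposition \ref{expo} then holds without \S3.1 and \S3.2, even if some pants are glued to themselves. So the construction applies to the decomposition found in Part A of \cite{GKM}, and yields a projective structure with at most one branch point.

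\section{Proof of Theorem \ref{thm2}}

\subsection{Almost every representation is non-resonant}

Non-resonance is an open condition. The variety $\mathrm{Hom}(\pi,\pgl)$ is irreducible if $k>0$. If $k=0$, it has $n$ irreducible components, distinguished by the lifting obstruction (see \cite{Li,LS}). Since $(g,k)\neq(1,1)$, we may fix a decomposition in which no pair of pants is glued to itself.

An element that is not $K$-non-resonant is a zero of the function
\[
\prod_{r}\ \prod_{\varsigma}\Big(\prod_j\big(\lambda_j\overline{\lambda}_{\varsigma(j)}\big)^{r_j}-1\Big),
\]
where $r$ runs over the vectors in the definition and $\varsigma$ over all permutations. This is symmetric in the $\lambda_j$ and in the $\overline\lambda_j$ separately, so it is real-analytic on $\pgl$. Reducibility on a pair of pants, and repeated eigenvalues at a puncture, are Zariski closed conditions. It is therefore enough to find, in each component, one representation that avoids all these loci.

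Assign a general diagonal conjugacy class of $\mathrm{SL}_n(\C)$ to each curve and puncture. If $k=0$, multiply the class at one end of one curve by an $n$-th root of unity. By \cite{Sou}, a non-scalar matrix in $\mathrm{SL}_n(\C)$ is a product of two matrices in $\mathrm{SL}_n(\C)$ with arbitrarily prescribed spectra. So the classes are realized on each pair of pants, and the realization is irreducible because the eigenvalues are general. These representations glue in $\pgl$, and the root of unity prescribes the lifting obstruction.

\subsection{The lower bound}

Consider the irreducible representations with distinct eigenvalues at each puncture. Their conjugacy classes form a complex orbifold $\mathfrak X$ of dimension $2h+k(n-1)$. Fixing the conjugacy classes at the punctures defines leaves of dimension $2h$. These are symplectic, with the form given by the cup product and the trace form \cite{Gol,GHJW}. We adapt the familiar fact that the opers on a fixed Riemann surface are isotropic.

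Fix $s<N_0$, and consider the equations with monodromy in $\mathfrak X$ and with $s$ distinct apparent singularities. In the charts of a projective structure on $X$, the lift of $f$ with Wronskian $1$ is annihilated by an operator
\[
\partial^n+Q_2\partial^{n-2}+\dots+Q_n ,
\]
where $Q_j$ has poles of order at most $j$ at the $k+s$ singular points. This operator determines $f$ up to $\pgl$. Locally over the Teichm\"uller space of $S_{g,k+s}$, such operators form a finite-dimensional analytic space. Having scalar monodromy at the last $s$ points is an analytic condition.

Our equations are therefore parametrized by countably many connected complex manifolds $B$, on each of which the exponents at the apparent singularities are constant. There is a holomorphic map from $B$ that records the pointed Riemann surface and the differences of the exponents at the punctures. Here the exponents are normalized so that $\varphi_{c,j}(0)\neq0$ in \eqref{local}. The target has dimension $3g-3+k+s+k(n-1)$. After subdividing, we may assume that this map and the monodromy map $B\to\mathfrak X$ have constant rank.

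We claim that each fibre of the first map has isotropic image in a leaf. Along a fibre the vanishing orders are constant, so the osculating flags $F_1\subset\dots\subset F_n$ of $f$ extend across the apparent singularities holomorphically in the parameters. Extend the bundle and the flag across $D$ using the frame $y,\theta y,\dots,\theta^{n-1}y$, where the lift $y$ has fixed exponents. In this frame the connection is logarithmic, and its residue is a companion matrix that does not depend on the parameters.

Let $L_i=F_i/F_{i-1}$. Although the $L_i$ are defined only locally, the bundles $\mathrm{Hom}(L_i,L_{i+1})$ are global. The connection induces sections of $\mathrm{Hom}(L_i,L_{i+1})\otimes\omega(D)$ whose divisors are fixed. These identify each $\mathrm{Hom}(L_i,L_{i+1})$ with a fixed holomorphic line bundle, in such a way that the sections themselves are fixed.

Choose smooth splittings of the flags, depending smoothly on the parameters and given near $D$ by the frame above. The connections now live on one smooth $\pgl$-bundle. Any derivative $\dot A$ of the connection along the fibre has upper triangular $(1,0)$-part and strictly upper triangular $(0,1)$-part. Hence, for any two such derivatives,
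\[
\mathrm{tr}(\dot A_1\wedge\dot A_2)=0\quad\text{pointwise}.
\]

Near $D$, the form $\dot A$ is holomorphic because the residue is fixed. No two exponents differ by a non-zero integer, so $\dot A$ is there the covariant derivative of a holomorphic section that vanishes on $D$. Cutting off this section gives a compactly supported representative of the class of $\dot A$. By Stokes' theorem, the symplectic pairing is then $\int_X\mathrm{tr}(\dot A_1\wedge\dot A_2)=0$. This proves the claim.

The rank of $B\to\mathfrak X$ is thus at most
\[
h+(3g-3+k+s)+k(n-1)=\dim\mathfrak X-(N_0-s).
\]
So the monodromies of equations with fewer than $N_0$ distinct apparent singularities form a set of measure zero. The last assertion of Theorem \ref{thm2} follows from Theorem \ref{thm1} and the congruence in \S2.1. \qed

\section{Proof of Theorem \ref{thm3}}

For a Hitchin representation $\rho$, lifted to $\mathrm{SL}_n(\R)$, let $\ell_\rho(\gamma)\in\R^n_0$ list the logarithms of the moduli of the eigenvalues of $\rho(\gamma)$ in decreasing order. Put $\iota(x_1,\dots,x_n)=(-x_n,\dots,-x_1)$, so that $\ell_\rho(\gamma^{-1})=\iota\ell_\rho(\gamma)$. Call a vector $x$ \textit{regular} if its coordinates are distinct, and write $x^+$ for its decreasing rearrangement.

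\subsection{A lemma on subspaces}

\begin{lem}\label{sort}
Let $\bb\subsetneq\R^n_0$ be a rational subspace that contains a regular vector. If $x^+\in\bb$ for every regular $x\in\bb$, then $\iota$ is the identity on $\bb$.
\end{lem}

\begin{proof}
The hyperplanes $x_i=x_j$ cut $\bb$ into chambers. The permutation that sorts a chamber maps an open subset of $\bb$ into $\bb$, so it preserves $\bb$. Hence the group $\mathsf W$ of permutations preserving $\bb$ acts simply transitively on the chambers. The element carrying a chamber to an adjacent one fixes their common wall pointwise, since a closed chamber contains at most one rearrangement of any vector. Thus $\mathsf W$ acts on $\bb$ as a Weyl group whose mirrors include all these hyperplanes.

If some element of $\mathsf W$ acts as $-1$, it reverses the order of the coordinates of a decreasing vector. It is then the permutation $j\mapsto n+1-j$, and we are done.

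Suppose not. The coordinates give $n$ distinct points of $\bb^*$. Their differences span $\bb^*$, and each difference is proportional to a root. For any three points, the three differences must then lie in the same irreducible factor. So $\mathsf W$ is irreducible. An irreducible Weyl group that does not contain $-1$ is simply laced, of rank at least two.

Every non-degenerate triangle on our points therefore has angles in $\{\pi/3,\pi/2,2\pi/3\}$, and so is equilateral. No three points are collinear, since comparison with a point off their line would make them pairwise equidistant. So the points form a regular simplex, and $\dim\bb=n-1$. This is a contradiction.
\end{proof}

\subsection{One non-resonant curve}

\begin{prop}\label{one}
Let $g\geq3$, and let $\rho$ be Hitchin and not conjugate to its dual. For every $K'$, some non-separating simple closed curve has $K'$-non-resonant image.
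\end{prop}

\begin{proof}
In this proof, all curves are simple and non-separating. Let $\mathcal H$ be the set of representations for which the statement fails for a given $K'$, and suppose that $\mathcal H\neq\emptyset$. For $\rho\in\mathcal H$ and a curve $\gamma$, let $\bb(\rho,\gamma)$ be the smallest rational subspace containing $\ell_\rho(\gamma)$. It is a proper subspace of $\R^n_0$. Call the pair $(\rho,\gamma)$ \textit{maximal} if this subspace has the largest dimension $d$ that occurs among all such pairs.

Let $(\rho,\gamma)$ be maximal, and put $\bb=\bb(\rho,\gamma)$. For $x\in\bb$, let $\rho_x$ be the twist deformation of $\rho$ along $\gamma$ by the matrix $e^x$, which is diagonal in the eigenbasis of $\rho(\gamma)$. It is Hitchin.

For matrices with real eigenvalues, resonance is the vanishing of the regular function $\prod_r(\prod_j\lambda_j^{2r_j}-1)$. Evaluated on the image of any curve under $\rho_x$, this is a Laurent polynomial in the $e^{x_j}$. It vanishes for $x\in2\Z\,\ell_\rho(\gamma)$, because those deformations are powers of a Dehn twist. Distinct rational functionals on $\bb$ take distinct values at $\ell_\rho(\gamma)$, so it vanishes on all of $\bb$. Since self-duality is a closed condition, $\rho_x\in\mathcal H$ for small $x\in\bb$.

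Let $\delta$ be a curve that meets $\gamma$ once. For a suitable orientation, $\rho_x(\delta)$ is conjugate to $\rho(\delta)e^x$. The map $\Phi(x)=\ell_{\rho_x}(\delta)$ is real-analytic on $\bb$. For small $x$, it takes values in the countable union of the rational subspaces of dimension $d$. By Baire's theorem and analyticity, one such subspace $\bb'$ contains $\Phi(\bb)$.

Apply Theorem \ref{hit}(b) to $\gamma$ and $\delta\gamma\delta^{-1}$. It shows that all principal minors of $\rho(\delta)$, in the eigenbasis of $\rho(\gamma)$, are non-zero. The traces and norms of the exterior powers of $\rho(\delta)e^{sx}$ then give
\[
\lim_{s\to\infty}\Phi(sx)/s=x^+\qquad\text{for regular }x\in\bb .
\]
Taking $x$ near $\ell_\rho(\gamma)$ shows that the span of $\Phi(\bb)$ contains $\bb$. So $\bb'=\bb$, and $\bb$ satisfies the hypothesis of Lemma \ref{sort}. We draw two conclusions:
\begin{itemize}
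\item $\iota$ fixes $\ell_\rho(\gamma)$;
\item there are arbitrarily small $x$ for which $(\rho_x,\delta)$ is maximal, since $\Phi(\bb)$ lies in no proper subspace of $\bb$.
\end{itemize}

Any curve $\gamma'$ is joined to $\gamma$ by a chain of curves in which consecutive ones meet once. Applying the second conclusion along the chain gives maximal pairs $(\rho',\gamma')$ with $\rho'$ arbitrarily close to $\rho$. By the first conclusion and continuity, $\iota$ fixes $\ell_\rho(\gamma')$. Thus $\rho$ and its dual have the same spectral radius on every curve. By Theorem \ref{hit}(c) they are conjugate, which is a contradiction.
\end{proof}

\subsection{Concluding the proof}

Fix a pants decomposition whose curves are all non-separating; then no pair of pants is glued to itself. Choose a primitive homology class that pairs non-trivially with each of these curves, and represent it by a simple closed curve $\gamma$. Let $C$ bound the geometric intersection numbers of $\gamma$ with the curves of the decomposition. Apply Proposition \ref{one} with $K'=CK$. After moving the whole configuration by a homeomorphism, we may assume that $\rho(\gamma)$ is $CK$-non-resonant. Put $\ell=\ell_\rho(\gamma)$, and let $\mathsf T$ be the Dehn twist about $\gamma$.

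For a curve $\delta$ of the decomposition, $\mathsf T^s\delta$ is represented by a word $\prod_ig_i\gamma^{\pm s}$ with $g_i\notin\langle\gamma\rangle$. Let $p$ and $q$ be the numbers of positive and negative signs. Then $p\neq q$ and $p+q\leq C$. By the transversality in Theorem \ref{hit}(a), the trace of each exterior power of the image of this word has a non-zero leading term as $s\to\infty$. Hence
\[
\ell_\rho(\mathsf T^s\delta)/s\longrightarrow p\,\ell+q\,\iota\ell .
\]

Let $r\in\Z^n_0$ be non-zero with $\max|r_j|\leq K$. Then
\[
r\cdot(p\,\ell+q\,\iota\ell)=(p\,r+q\,\iota r)\cdot\ell .
\]
The vector $p\,r+q\,\iota r\in\Z^n_0$ is non-zero because $p\neq q$, and its entries are bounded by $CK$. So the right side is non-zero.

For large $s$, all the curves $\mathsf T^s\delta$ therefore have $K$-non-resonant image. The restriction of $\rho$ to each pair of pants is irreducible, by Theorem \ref{hit}(b) applied to two of its boundary curves. Hence $\rho$ is $K$-non-resonant. A Zariski dense representation with $n\geq3$ is not conjugate to its dual, and for $n=2$ the conclusion of Theorem \ref{thm1} holds by uniformization. This proves Theorem \ref{thm3}. \qed

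\end{document}
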